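\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{exam}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Ham}{\mathit{Ham}}
\newcommand{\tHam}{\widetilde{\mathit{Ham}}}
\newcommand{\Symp}{\mathit{Symp}}
\newcommand{\Sp}{\mathit{Sp}}
\newcommand{\Hb}{\overline{H}{}_b}
\newcommand{\Hcb}{\overline{H}{}_{cb}}
\newcommand{\id}{\mathbf{1}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Independent bounded classes\\ of Hamiltonian groups}
\author{Claude}
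\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We show that the group of Hamiltonian diffeomorphisms of any closed
symplectic manifold has non-zero bounded cohomology in every even
degree. More precisely, the bounded classes obtained by averaging
cocycles of the linear symplectic group (following A.~Reznikov)
generate a free graded-commutative algebra. Moreover, they satisfy no
relations with the classes which are continuous in the $C^0$-topology
or in Hofer's metric, in particular with those coming from Floer
theory. No assumption on the fundamental group is made. The proofs are
based on a construction of approximate group actions by means of
rapidly oscillating Hamiltonians.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Two sources of bounded classes}

Let $(M^{2n},\omega)$, $n\geq 1$, be a closed connected symplectic
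manifold. The group $\Ham(M)$ of its Hamiltonian diffeomorphisms and
the universal cover $\tHam(M)$ are perfect \cite{Ban}, so they have no
non-zero homomorphisms to $\R$. They often have non-trivial
quasi-morphisms, and these give rise to bounded cohomology classes of
degree two of the discrete group $\Ham(M)$. The present paper deals
with higher degrees. We shall be concerned with two kinds of classes.

\medskip
\noindent{\sc Classes which see the map:} One can record how a
diffeomorphism drags points along loops in $M$ or, if $M$ is a surface,
how it braids finite configurations of points. One can also record its
spectral invariants, which leads to the Calabi quasi-morphisms of Entov
and Polterovich \cite{EP}. The resulting cocycles are continuous either
in the $C^0$-topology or in Hofer's metric.

\medskip
\noindent{\sc Classes which see the differential:} One can evaluate a
cocycle of the linear group $\Sp(2n,\R)$ on the differentials of
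symplectomorphisms and integrate over $M$. Such classes were introduced
by Reznikov \cite{Re}. He detected them on the full symplectomorphism
groups of tori by restricting to $\Sp(2n,\Z)$, a subgroup which meets
the Hamiltonian group only in the identity. The class of degree two is
well studied. It is the coboundary of Shelukhin's quasi-morphism on
$\tHam(M)$ \cite{Sh}; see \cite{BG,En,Py} for earlier cases and
\cite{KKMMM} for its behavior on larger groups.

\medskip
Brandenbursky and Marcinkowski \cite{BM} constructed non-trivial bounded
classes of degree three on transformation groups of manifolds with a
large fundamental group. Kimura \cite{Ki} treated the disc and other
surfaces, and Nitsche \cite{Ni} passed to all even degrees. Recently
Brandenbursky \cite{Br} proved that the bounded cohomology of $\Ham(M)$
is infinite-dimensional in every degree $\geq 2$ if $M$ is a surface, or
if $\pi_1(M)$ satisfies certain conditions which hold, for instance, in
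negative curvature. All these results rest on the fundamental group of
$M$ or of its configuration spaces. They leave open the following
question: {\it does every Hamiltonian group have non-zero bounded
cohomology in arbitrarily high degrees?} To our knowledge, the answer
was unknown already for $\C P^2$.

We answer this question in the affirmative, and we determine all the
polynomial relations between the bounded Reznikov classes. Informally,
the results are as follows.

\medskip
\noindent{\bf \underline{Non-vanishing}:} For every $M$, the group
$\Ham(M)$ has classes of positive norm in every even degree
(Corollary~\ref{cor-even}).

\medskip
\noindent{\bf \underline{No relations}:} The Reznikov classes generate a
free graded-commutative algebra. It contains a polynomial algebra in
$2^n-1$ variables (Theorem~\ref{thm-free}). This can be viewed as a
bounded counterpart of the Miller--Morita theorem \cite{Mi,Mo} on the
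tautological classes of surface bundles. In contrast to that theorem, no
stabilization of the manifold is needed.

\medskip
\noindent{\bf \underline{No interaction}:} This algebra remains free when
the continuous classes are allowed as coefficients
(Theorem~\ref{thm-main}).

\medskip
Let us comment on the method. Cup products of bounded classes are
usually detected on products of commuting subgroups, as in the works of
L\"oh \cite{Lo} and Nitsche \cite{Ni}. We use the group
$$\Ham(M)\times\Sp(2n,\R)\times\ldots\times\Sp(2n,\R)\;,$$
which acts on $M$ only in an approximate sense. Paint $M$ in $k$ colors,
in very thin stripes. We show that after a perturbation which is both
$C^0$-small and Hofer-small, a given symplectomorphism nearly preserves
the colors, and its differential is close to a prescribed matrix on most
points of each color. The relations of the group hold only in the limit.
This turns out to be harmless, thanks to the recent discovery
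\cite{Split} that bounded classes survive the pull-back under any
surjective homomorphism.

\subsection{Preliminaries on bounded cohomology}\label{subsec-prelim}

For a group $G$, let $C^d_b(G)$ be the space of bounded functions
$G^d\to\R$ with the uniform norm. The differential and the product are
\begin{align*}
\partial c\,(g_1,\ldots,g_{d+1})={}&c(g_2,\ldots,g_{d+1})
+\sum_{i=1}^d(-1)^ic(g_1,\ldots,g_ig_{i+1},\ldots,g_{d+1})\\
&+(-1)^{d+1}c(g_1,\ldots,g_d)\;,\\
(c\cup c')(g_1,\ldots,g_{p+q})={}&c(g_1,\ldots,g_p)\,
c'(g_{p+1},\ldots,g_{p+q})\;.
\end{align*}
We work with the {\it reduced} bounded cohomology $\Hb^*(G)$, the quotient
of the space of cocycles by the closure of the space of coboundaries. It
is a graded-commutative algebra, and each $\Hb^d(G)$ carries the quotient
norm. A class which is non-zero in $\Hb^*(G)$ is, of course, non-zero in
the usual bounded cohomology \cite{Gr}. In the notation $\Hb^*(G)$ the
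group is always considered as discrete.

Abbreviate $\Sp=\Sp(2n,\R)$. Using only continuous cochains on this Lie
group we get the algebra $\Hcb^*(\Sp)$. Put
$$W:=\bigoplus_{d>0}\Hcb^d(\Sp)\;.$$
We shall need two known facts about this graded vector space.

\begin{itemize}
\item[(W1)] The natural map $W\to\Hb^*(\Sp)$ is injective. Indeed, its
composition with the restriction to a lattice in $\Sp$ preserves the norm
\cite[Section 8.6]{Mon}.

\item[(W2)] The space $W$ surjects onto the positive-degree part of the
continuous cohomology $H^*_c(\Sp)$, whose Poincar\'e polynomial is
$\prod_{i=1}^n(1+t^{2i})$. Indeed, by the van Est theorem $H^*_c(\Sp)$ is
the cohomology of the complex Lagrangian Grassmannian, and each of its
classes has a bounded representative \cite{HO}. A bounded class of norm
zero vanishes on all the cycles of a cocompact lattice. Since
$H^*_c(\Sp)$ injects into the cohomology of such a lattice, this class
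vanishes in $H^*_c(\Sp)$.
\end{itemize}

\subsection{Reznikov classes}\label{subsec-rez}

{\bf From now on $G$ is any group with
$\Ham(M)\subset G\subset\Symp(M)$.} We write $\vol$ for the symplectic
volume, normalized by $\vol(M)=1$.

Choose finitely many disjoint open Darboux charts whose union has full
measure, and a Borel symplectic trivialization of $TM$ which is the
coordinate one in these charts. Let $D(g,x)\in\Sp$ be the matrix of the
differential of $g\in G$ at $x$. Then
\begin{equation}\label{eq-chain}
D(gh,x)=D(g,hx)\,D(h,x)\;.
\end{equation}
For a bounded continuous cochain $c$ on $\Sp$ put
\begin{multline}\label{eq-K}
Kc\,(g_1,\ldots,g_d):=\\
\int_M c\big(D(g_1,g_2\cdots g_dx),\,D(g_2,g_3\cdots g_dx),\ldots,
D(g_d,x)\big)\,d\vol(x)\;.
\end{multline}
By \eqref{eq-chain} and the invariance of the volume, $K$ commutes with
$\partial$. It does not increase the norm, and hence induces a linear map
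$$\kappa:W\to\Hb^*(G)\;.$$
We call the classes $\kappa(a)$ the {\it Reznikov classes}. The map
$\kappa$ extends to a homomorphism from $\Sym(W)$, the free
graded-commutative algebra on the graded {\it vector space} $W$. The
product of $\Hcb^*(\Sp)$ plays no role here: for instance, $a\cup a$ is
an element of $W$, while $a\cdot a\in\Sym(W)$ is a word of length two.

\begin{thm}\label{thm-free}
For every closed connected symplectic manifold $M$ the homomorphism
$\kappa:\Sym(W)\to\Hb^*(G)$ is injective.
\end{thm}

By (W2), the space $W$ contains $2^n-1$ linearly independent classes of
even degrees. One of them, say $a_2$, has degree two. Counting the
monomials in these classes we get the following result.

\begin{cor}\label{cor-even}
The class $e:=\kappa(a_2)$ is not nilpotent. In particular,
$$\Hb^{2k}(\Ham(M))\neq 0\quad\text{for all } k\geq 1\;.$$
Moreover, $\dim\Hb^{2k}(G)\geq c_n\,k^{2^n-2}$ for all $k\geq 1$, where
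$c_n>0$ depends only on $n$.
\end{cor}

\begin{exam}
Let $M$ be $\C P^2$, a $K3$ surface, or any other closed symplectic
four-manifold. Then $\Hb^*(\Ham(M))$ contains a polynomial algebra on
three generators, of degrees $2$, $4$ and $6$.
\end{exam}

\subsection{Continuous classes}\label{subsec-cont}

Fix a Riemannian metric on $M$, and for $g,h\in G$ put
$$\dist(g,h):=d_{C^0}(g,h)+\|g^{-1}h\|_{\mathit{Hofer}}\;.$$
The Hofer norm of a non-Hamiltonian map is taken to be $+\infty$. The
$C^0$-topology is a group topology, and the Hofer norm is invariant under
conjugation by symplectomorphisms. Thus $\dist$ turns $G$ into a
topological group. {\bf Convergence in $G$ is always understood in the
sense of $\dist$.}

\begin{defin}
A class in $\Hb^d(G)$ is called {\it continuous} if it is represented by
a bounded cocycle which is continuous on $G^d$. Continuous classes form a
graded subalgebra $\cC\subset\Hb^*(G)$ containing $1$.
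\end{defin}

Both $C^0$-continuous and Hofer-continuous cocycles, as well as their
products, represent classes in $\cC$. Here is our main result.

\begin{thm}\label{thm-main}
For every closed connected symplectic manifold $M$ the map
$$\cC\otimes\Sym(W)\to\Hb^*(G)\;,\qquad z\otimes P\mapsto z\cup\kappa(P)\;,$$
is injective.
\end{thm}

Theorem~\ref{thm-free} is obtained by restricting to $1\otimes\Sym(W)$.
Let us list two more immediate consequences.

\begin{cor}\label{cor-cont}\
\begin{itemize}
\item[(i)] If $P\in\Sym(W)$ is not a constant, the class $\kappa(P)$ is
not continuous.
\item[(ii)] Multiplication by $e^k$ is injective on $\cC$. In particular,
for all $d,k\geq 0$ one has $\dim\Hb^{d+2k}(G)\geq\dim\cC^d$.
\end{itemize}
\end{cor}

\begin{exam}[Calabi quasi-morphisms]
Let $G=\Ham(M)$, and let $\mu$ be a homogeneous Hofer-Lipschitz
quasi-morphism on $\tHam(M)$. It is additive on commuting pairs of
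elements, so $\partial\mu$ descends to a Hofer-continuous bounded cocycle
on $G$. The map $\mu\mapsto[\partial\mu]\in\cC^2$ is injective, because
$\tHam(M)$ is perfect and the space of coboundaries is closed in degree
two \cite{MM}.

Thus, for the quasi-morphism $\mu$ constructed in \cite{EP} for $\C P^n$,
all the classes $[\partial\mu]\cup\kappa(P)$ with $P\neq0$ are non-zero,
and none of them lies in the algebra of Reznikov classes. For certain
toric blow-ups of $\C P^2$ there are infinitely many linearly independent
quasi-morphisms $\mu$ as above \cite{FOOO}. For these manifolds
$\Hb^{2k}(G)$ is infinite-dimensional for all $k\geq1$.
\end{exam}

\subsection{Discussion and open questions}

Our results give a lower bound for $\Hb^*(\Ham(M))$, not a computation.
For a general $M$ they fall short of what is known for surfaces in two
respects: we get neither classes of odd degree nor infinitely many
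independent classes in a fixed degree.

\medskip
\noindent{\bf Question.} Is there a closed symplectic manifold for which
the map $\kappa:\Sym(W)\to\Hb^*(\Ham(M))$ is an isomorphism?

\medskip
Let us also emphasize that the theorems concern {\it bounded} cohomology.
Their analogues in ordinary cohomology are false: the class $e$ becomes a
coboundary whenever Shelukhin's quasi-morphism descends to $\Ham(M)$.
Finally, one cannot simply drop the assumption that $M$ is closed. The
group of compactly supported Hamiltonian diffeomorphisms of $\R^{2n}$ has
no bounded cohomology in positive degrees \cite{CFLM}.

\medskip
\noindent{\sc Organization of the paper:} In Section~\ref{sec-osc} we
construct the approximate actions. This is the only place where
symplectic geometry is used. In Section~\ref{sec-split} we prove the
splitting lemma for surjective homomorphisms. In Section~\ref{sec-limit}
we combine these results and map our classes to the bounded cohomology of
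$G\times\Sp^k$. In Section~\ref{sec-products} we analyze this product and
prove Theorem~\ref{thm-main}.

\section{Rapidly oscillating Hamiltonians}\label{sec-osc}

The constructions of this section are in the spirit of Alberti's
Lusin-type theorem for gradients \cite{Al} and of Katok's lemma on
rearranging measure by Hamiltonian diffeomorphisms \cite{Ka}. We write
$X_u$ for the Hamiltonian vector field of a function $u$. Three
elementary tools will be used.

\medskip
\noindent{\sc Sawtooth:} For $0<\eta<1/2$ put
$J_\eta=(-\frac12+\eta,\frac12-\eta)$. Choose a smooth odd $1$-periodic
function which equals $t$ on $J_\eta$, and let $h=h_\eta$ be a primitive
of it. Then $h$ is $1$-periodic, and
\begin{equation}\label{eq-saw}
h'(t)\equiv t\ (\mathrm{mod}\ 1)\;,\quad h''(t)=1\qquad
\forall t\in J_\eta+\Z\;.
\end{equation}

\medskip
\noindent{\sc Equidistribution:} If $u$ is smooth and $du\neq0$ almost
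everywhere, the measure $u_*\vol$ is absolutely continuous. By the
Riemann--Lebesgue lemma, the distribution of $u/\delta$ modulo $1$
converges weakly to the uniform one as $\delta\to0$.

\medskip
\noindent{\sc Continuity in measure:} If $t_i\to\id$ in $G$ and $A$ is a
Borel map from $M$ to a separable metric space, then
\begin{equation}\label{eq-lusin}
A\circ t_i\to A\quad\text{in measure}\;.
\end{equation}
Indeed, by Lusin's theorem $A$ is uniformly continuous on a compact set
$C$ of nearly full measure, and $C\cap t_i^{-1}(C)$ has nearly full
measure as well.

\subsection{Prescribing the differential}

\begin{prop}\label{prop-diff}
For every Borel map $A:M\to\Sp$ there is a sequence $t_i\in\Ham(M)$ such
that $t_i\to\id$ and $D(t_i,\cdot)\to A$ in measure.
\end{prop}

\begin{proof}
Let $\cA$ be the set of maps $A$ for which the conclusion holds. By a
diagonal argument, $\cA$ is closed under convergence in measure. It is
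also closed under pointwise products. Indeed, if $t_i$ and $t_i'$ are
sequences for $A$ and $A'$, then
$$D(t_it_i',x)=D(t_i,t_i'x)\,D(t_i',x)\;.$$
The first factor tends to $A$ in measure, by \eqref{eq-lusin} and since
$t_i'$ preserves the volume.

Let $B$ be an open ball whose closure lies in one of the Darboux charts
fixed in Section~\ref{subsec-rez}. Let $\ell\neq 0$ be a linear function
of the coordinates, let $\sigma\in\R$, and consider the symplectic
transvection
$$T\xi=\xi+\sigma\,\ell(\xi)\,X_\ell\;.$$
We claim that the map which equals $T$ on $B$ and the identity matrix
outside $B$ belongs to $\cA$. Take concentric balls
$B''\Subset B'\Subset B$ and a cut-off function $\chi$ which is supported
in $B$ and equals $1$ on $B'$. Let $t_\delta$ be the time-one map of
$$\sigma\,\delta^2\,\chi\cdot h(\ell/\delta)\;.$$
This Hamiltonian is $O(\delta^2)$ and its vector field is $O(\delta)$,
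so $t_\delta\to\id$ as $\delta\to0$. For small $\delta$ the trajectories
starting in $B''$ stay in $B'$, where $\ell$ is conserved. Hence on $B''$
$$t_\delta(x)=x+\sigma\delta\,h'(\ell(x)/\delta)\,X_\ell\;.$$
By \eqref{eq-saw}, $D(t_\delta,x)=T$ whenever $x\in B''$ and
$\ell(x)/\delta\in J_\eta+\Z$. Outside $B$ the matrix $D(t_\delta,x)$ is
the identity. The remaining points have measure at most
$\vol(B\setminus B'')+2\eta+o(1)$, which can be made arbitrarily small.
The claim follows.

Every symplectic matrix is a product of transvections. Therefore $\cA$
contains every map which is constant on each of finitely many disjoint
balls as above and equals the identity matrix elsewhere. By the Vitali
covering theorem such maps are dense with respect to convergence in
measure.
\end{proof}

\subsection{Matching stripes}

A function $f$ defines a pattern of thin stripes on $M$ by means of its
{\it phase} $f/\delta$ modulo $1$. The next result says that any two such
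patterns can be nearly matched by a small diffeomorphism.

\begin{prop}\label{prop-stripes}
Let $f_0,f_1\in C^\infty(M)$ be functions whose differentials are non-zero
almost everywhere. There is a family $s_\delta\in\Ham(M)$ such that, as
$\delta\to0$, we have $s_\delta\to\id$ and
$$\frac{f_1\circ s_\delta-f_0}{\delta}\to0
\quad\text{in measure, as maps } M\to\R/\Z\;.$$
\end{prop}

\begin{proof}
Put $u=f_0-f_1$ and $b=df_1(X_u)=df_1(X_{f_0})$. Assume first that
$b\neq0$ almost everywhere. Then also $du\neq0$ almost everywhere.

Fix $\eta>0$ and choose a smooth function $w$ such that $wb=1$ outside a
set of measure less than $\eta$. For instance, take $w=\psi(b)$, where
$\psi$ is smooth and $\psi(t)=1/t$ outside a small neighborhood of $0$.
Let $s_\delta$ be the time-one map of $\delta^2\,w\cdot h(u/\delta)$. The
corresponding vector field is
$$Y=\delta\,w\,h'(u/\delta)\,X_u+\delta^2\,h(u/\delta)\,X_w\;.$$
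In particular, $s_\delta\to\id$. Let $x_t$, $t\in[0,1]$, be the trajectory
of a point $x$. It stays within distance $O(\delta)$ of $x$. Since
$du(X_u)=0$, we have $du(Y)=O(\delta^2)$, and so
$$u(x_t)/\delta=u(x)/\delta+O(\delta)\;.$$
Therefore
$$\frac{d}{dt}f_1(x_t)=\delta\,w(x)\,b(x)\,h'(u(x)/\delta)+O(\delta^2)\;.$$
For fixed $\eta$ all the estimates are uniform in $x$ and $t$.
Integrating over $t$ we get
$$\frac{f_1(s_\delta x)-f_0(x)}{\delta}
=-\frac{u(x)}{\delta}+w(x)\,b(x)\,h'\Big(\frac{u(x)}{\delta}\Big)
+O(\delta)\;.$$
By \eqref{eq-saw}, the right-hand side is $O(\delta)$ modulo $1$ provided
that $w(x)b(x)=1$ and $u(x)/\delta\in J_\eta+\Z$. The remaining points
have measure at most $3\eta+o(1)$. Letting $\eta$ tend to zero
sufficiently slowly as $\delta\to0$, we get the desired family.

In the general case embed $M$ into a Euclidean space. By Fubini's
theorem, almost every linear function $f_2$ on this space satisfies
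$df_2(X_{f_0})\neq0$ and $df_2(X_{f_1})=-df_1(X_{f_2})\neq0$ almost
everywhere on $M$. The case already proved gives families $s_\delta'$ and
$s_\delta''$ for which $(f_1\circ s'_\delta-f_2)/\delta$ and
$(f_2\circ s''_\delta-f_0)/\delta$ tend to zero modulo $1$ in measure.
Since
$$f_1\circ s_\delta's_\delta''-f_0
=(f_1\circ s'_\delta-f_2)\circ s''_\delta+(f_2\circ s''_\delta-f_0)\;,$$
the family $s_\delta=s_\delta's_\delta''$ is as required.
\end{proof}

\subsection{An approximate action}

Fix an integer $k\geq1$ and put
$$Q:=G\times\Sp^k\;.$$
We write its elements as $q=(g,A_1,\ldots,A_k)$. A {\it coloring} is a
Borel map $j:M\to\{1,\ldots,k\}$.

\begin{prop}\label{prop-action}
For every finite set $S\subset Q$ and every $\varepsilon>0$ there exist a
coloring $j$ and elements $\phi_q\in G$, $q=(g,A_1,\ldots,A_k)\in S$, with
the following properties:
\begin{itemize}
\item[(i)] $|\vol(j^{-1}(r))-1/k|<\varepsilon$ for $r=1,\ldots,k$;
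\item[(ii)] $\dist(\phi_q,g)<\varepsilon$;
\item[(iii)] outside a set of measure less than $\varepsilon$,
$$j(\phi_qx)=j(x)\quad\text{and}\quad
\|D(\phi_q,x)-A_{j(x)}\|<\varepsilon\;.$$
\end{itemize}
\end{prop}

\begin{proof}
Take a Morse function $f$ on $M$ and divide $\R/\Z$ into $k$ half-open
arcs of equal length. Let $j_\delta(x)$ be the number of the arc
containing $f(x)/\delta$. By equidistribution, $j_\delta$ satisfies (i)
for all small $\delta$.

For each $q\in S$ apply Proposition~\ref{prop-stripes} to $f_0=f$ and
$f_1=f\circ g$, and put $g_\delta=gs_\delta$. Then $g_\delta\to g$, and
the difference between the phases of $f\circ g_\delta$ and $f$ tends to
zero in measure. By equidistribution, the phase of $f$ is close to an
endpoint of an arc only on a set of small measure. Hence
$$\vol\{j_\delta\circ g_\delta\neq j_\delta\}\to0\;.$$
Since $S$ is finite, we can {\it fix} $\delta$ so that (i) holds and, for
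every $q\in S$, both this volume and $\dist(g_\delta,g)$ are less than
$\varepsilon/2$. Put $j=j_\delta$.

Next, for each $q\in S$ let $t_i$ be the sequence given by
Proposition~\ref{prop-diff} for the map
$$x\mapsto D(g_\delta,x)^{-1}A_{j(x)}\;.$$
Then $g_\delta t_i\to g_\delta$ as $i\to\infty$. Applying
\eqref{eq-lusin} to the maps $j\circ g_\delta$ and $D(g_\delta,\cdot)$ we
see that $j\circ g_\delta t_i\to j\circ g_\delta$ and
$$D(g_\delta t_i,x)=D(g_\delta,t_ix)\,D(t_i,x)\to A_{j(x)}$$
in measure. It remains to put $\phi_q=g_\delta t_i$ with $i$ large
enough.
\end{proof}

\section{Splitting a surjection}\label{sec-split}

The injectivity of the pull-back under a surjection, and the idea of
obtaining it from a convex splitting, are due to \cite{Split}. For
completeness we prove the version which we need.

\begin{lemma}\label{lem-split}
Let $\pi:F\to Q$ be a surjective homomorphism of groups. There are linear
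maps $T:C^d_b(F)\to C^d_b(Q)$ of norm at most $1$ such that
$T\partial=\partial T$ and $T\pi^*$ is the identity.
\end{lemma}

\begin{proof}
Consider the {\it means} on $F$, that is, the positive linear functionals
$m$ on $\ell^\infty(F)$ with $m(1)=1$. Equip them with the weak-$*$
topology, and write $m(\varphi)=\int\varphi(x)\,dm(x)$. Define the
product of two means by
\begin{equation}\label{eq-conv}
(mm')(\varphi)=\int\Big(\int\varphi(xy)\,dm'(y)\Big)dm(x)\;.
\end{equation}
This product is associative, affine in each factor and continuous in the
left factor. Let $\cM_q$ be the set of means which give mass $1$ to
$\pi^{-1}(q)$. It is non-empty, convex and compact, and
$\cM_q\cM_{q'}\subset\cM_{qq'}$.

By Zorn's lemma there is a minimal non-empty closed convex subset
$L\subset\cM_1$ with $\cM_1L\subset L$. Take any $m\in L$. The continuous
affine map $l\mapsto lm$ of $L$ into itself has a fixed point, by the
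Markov--Kakutani theorem. Its fixed point set is closed, convex and
invariant under left multiplication by $\cM_1$, and hence equals $L$.
Thus $lm=l$ for all $l,m\in L$. Fix $p\in L$. Then
\begin{equation}\label{eq-idem}
pp=p\quad\text{and}\quad pmp=p\quad\forall m\in\cM_1\;.
\end{equation}

We claim that the mean $m_q:=pmp\in\cM_q$ does not depend on the choice
of $m\in\cM_q$. Indeed, take $m,m'\in\cM_q$ and $m''\in\cM_{q^{-1}}$, and
put $\alpha=pmp$, $\alpha'=pm'p$, $\beta=pm''p$. By \eqref{eq-idem} we
have $\alpha\beta=\beta\alpha'=p$, so that
$$\alpha=\alpha p=\alpha\beta\alpha'=p\alpha'=\alpha'\;.$$
The claim follows. It implies that $m_qm_{q'}=m_{qq'}$ for all
$q,q'\in Q$. Now put
$$Tc\,(q_1,\ldots,q_d):=\int\cdots\int c(x_1,\ldots,x_d)\,
dm_{q_d}(x_d)\cdots dm_{q_1}(x_1)\;,$$
where the innermost integration is over $x_d$. Clearly $\|T\|\leq1$, and
$T\pi^*$ is the identity because $m_q\in\cM_q$. Finally, $T$ commutes
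with each term in the formula for $\partial$. For the first and the last
terms this holds since means have total mass $1$. For the other terms it
follows from \eqref{eq-conv} and the identity
$m_{q_i}m_{q_{i+1}}=m_{q_iq_{i+1}}$.
\end{proof}

\section{Passing to the limit}\label{sec-limit}

We return to the group $Q=G\times\Sp^k$. Denote by $p_0:Q\to G$ and
$p_1,\ldots,p_k:Q\to\Sp$ the projections. Define a homomorphism of graded
algebras
$$\Psi_k:\cC\otimes\Sym(W)\to\Hb^*(Q)$$
by
$$\Psi_k(z\otimes1)=p_0^*z\;,\qquad
\Psi_k(1\otimes a)=\frac1k\sum_{r=1}^kp_r^*a\qquad
(z\in\cC,\ a\in W)\;.$$
Write $\Psi:\cC\otimes\Sym(W)\to\Hb^*(G)$ for the map appearing in
Theorem~\ref{thm-main}.

\begin{prop}\label{prop-norm}
For every $k\geq1$ and every element $R\in\cC\otimes\Sym(W)$ of pure
degree,
$$\|\Psi_k(R)\|\leq\|\Psi(R)\|\;.$$
\end{prop}

\begin{proof}
Let $F$ be the free group generated by the {\it set} $Q$, and let
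$\pi:F\to Q$ be the tautological surjection. The pairs
$\nu=(S,\varepsilon)$ form a directed set, with $S$ increasing and
$\varepsilon$ decreasing. For each $\nu$, Proposition~\ref{prop-action}
provides a coloring $j_\nu$ and elements $\phi_q$. Define a homomorphism
$\rho_\nu:F\to G$ by sending the generator $q$ to $\phi_q$ if $q\in S$,
and to $\id$ otherwise.

\medskip
\noindent{\sc Convergence of words:} We say that a net $\psi_\nu\in G$
{\it represents} the element $(g,A_1,\ldots,A_k)\in Q$ if
$$\psi_\nu\to g\;,\qquad\vol\{j_\nu\circ\psi_\nu\neq j_\nu\}\to0\;,$$
and $D(\psi_\nu,x)-A_{j_\nu(x)}\to0$ in measure. If $\psi_\nu$ and
$\psi'_\nu$ represent $q$ and $q'$, then $\psi_\nu\psi'_\nu$ represents
$qq'$, and $\psi_\nu^{-1}$ represents $q^{-1}$. Indeed, all the maps
involved preserve the volume, and
$$D(\psi_\nu\psi'_\nu,x)=D(\psi_\nu,\psi'_\nu x)\,D(\psi'_\nu,x)\;,\qquad
D(\psi_\nu^{-1},x)=D(\psi_\nu,\psi_\nu^{-1}x)^{-1}\;.$$
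Here $\psi'_\nu x$ and $\psi_\nu^{-1}x$ have the same color as $x$ outside
a set whose measure tends to zero. By construction, $\rho_\nu(w)$
represents $\pi(w)$ when $w$ is a generator. Hence the same is true for
every $w\in F$.

\medskip
\noindent{\sc Convergence of cochains:} Given bounded cochains $c$ on $G$
and $\widehat c$ on $Q$, write $c\rightsquigarrow\widehat c$ if
$\rho_\nu^*c\to\pi^*\widehat c$ pointwise. This relation respects linear
combinations and cup products. If $z$ is a continuous bounded cochain on
$G$, then clearly
$$z\rightsquigarrow p_0^*z\;.$$
If $c$ is a continuous bounded $d$-cochain on $\Sp$, then
$$Kc\rightsquigarrow\frac1k\sum_{r=1}^kp_r^*c\;.$$
To see this, fix $w_1,\ldots,w_d\in F$ and substitute
$g_i=\rho_\nu(w_i)$ into \eqref{eq-K}. Outside a set whose measure tends
to zero, all the points $g_i\cdots g_dx$ have the same color as $x$. Since
$c$ is continuous, the integrand differs from
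$$(p_{j_\nu(x)}^*c)\big(\pi(w_1),\ldots,\pi(w_d)\big)$$
by a function which tends to zero in measure. This function is bounded by
$2\|c\|$, so its integral tends to zero. It remains to use
Proposition~\ref{prop-action}(i).

We conclude that $\Psi(R)$ and $\Psi_k(R)$ are represented by cocycles $c$
and $\widehat c$ with $c\rightsquigarrow\widehat c$.

\medskip
\noindent{\sc Comparison of the norms:} Let $c=c'+\partial b$, where $b$
is any bounded cochain on $G$. The nets $\rho_\nu^*c'$ and $\rho_\nu^*b$
are uniformly bounded. By Tychonoff's theorem, along a subnet they
converge pointwise to bounded cochains $c'_\infty$ and $b_\infty$ on $F$.
We have
$$\pi^*\widehat c=c'_\infty+\partial b_\infty\;,\qquad
\|c'_\infty\|\leq\|c'\|\;.$$
Applying the map $T$ of Lemma~\ref{lem-split} we get
$\widehat c=Tc'_\infty+\partial Tb_\infty$. Thus
$\|\Psi_k(R)\|\leq\|c'\|$. Taking the infimum over $b$ completes the
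proof.
\end{proof}

\section{Independence of products}\label{sec-products}

It remains to show that the maps $\Psi_k$ have no common kernel. The
following lemma serves as a substitute for the K\"unneth formula. It is a
variant of the pairing argument of \cite{Lo,Ni}.

\begin{lemma}\label{lem-cross}
For any groups $G_1,G_2$ the cross product
$$\Hb^*(G_1)\otimes\Hb^*(G_2)\to\Hb^*(G_1\times G_2)\;,\qquad
a\otimes b\mapsto a\times b:=\mathrm{pr}_1^*a\cup\mathrm{pr}_2^*b\;,$$
is injective. Here $\otimes$ is the algebraic tensor product.
\end{lemma}

\begin{proof}
For $c\in C_b^{p+q}(G_1\times G_2)$ define a bounded function $c^{p,q}$
on $G_1^p\times G_2^q$ as follows. Its value at
$(g_1,\ldots,g_p;h_1,\ldots,h_q)$ is the signed sum of the values of $c$
on all the shuffles of the sequences
$$(g_1,1),\ldots,(g_p,1)\quad\text{and}\quad(1,h_1),\ldots,(1,h_q)\;.$$
Since the Eilenberg--Zilber shuffle map is a chain map, for every
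$c\in C_b^{p+q-1}(G_1\times G_2)$ we have
\begin{equation}\label{eq-EZ}
(\partial c)^{p,q}=\partial_1c^{p-1,q}+(-1)^p\,\partial_2c^{p,q-1}\;.
\end{equation}
Here $\partial_i$ acts on the variables from $G_i$, and the terms with a
negative index are omitted.

Let $\lambda_1$ and $\lambda_2$ be bounded linear functionals on
$\Hb^p(G_1)$ and $\Hb^q(G_2)$. By the Hahn--Banach theorem they are
induced by bounded functionals on $C_b^p(G_1)$ and $C_b^q(G_2)$ which
vanish on coboundaries. We denote those by the same letters. Let
$\lambda(c)$ be the number obtained from $c^{p,q}$ by applying first
$\lambda_2$ in the variables from $G_2$, and then $\lambda_1$ in the
variables from $G_1$. The operator $\partial_1$ is given by a finite sum,
so it commutes with $\lambda_2$. Thus \eqref{eq-EZ} shows that $\lambda$
vanishes on coboundaries. Being bounded, it defines a functional on
$\Hb^{p+q}(G_1\times G_2)$.

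Every bounded class has a normalized representative, that is, one which
vanishes as soon as one of its arguments is the identity. (The usual
normalizing homotopy is a finite sum in each degree, and hence preserves
boundedness.) Let $a$ and $b$ be normalized cocycles with
$\deg a+\deg b=p+q$. A shuffle can contribute to $(a\times b)^{p,q}$ only
if its first $\deg a$ entries come from $G_1$ and its last $\deg b$
entries come from $G_2$. Therefore
$$\lambda(a\times b)=\begin{cases}\lambda_1(a)\,\lambda_2(b)&
\text{if }\deg a=p\;,\\ 0&\text{otherwise}\;.\end{cases}$$
The functionals $\lambda_1\otimes\lambda_2$ separate the points of the
algebraic tensor product of two normed spaces, and the lemma follows.
\end{proof}

\medskip
\noindent{\bf Proof of Theorem~\ref{thm-main}:} Put $B=\Hb^*(\Sp)$ and
write $B=\R\oplus B^+$, where $B^+$ is the part of positive degree. In
view of (W1) we consider $W$ as a subspace of $B^+$. Define a homomorphism
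of graded algebras
$$\Phi_k:\Sym(W)\to B^{\otimes k}\;,\qquad
\Phi_k(a)=\frac1k\sum_{r=1}^k
1^{\otimes(r-1)}\otimes a\otimes1^{\otimes(k-r)}\quad(a\in W)\;.$$

We claim that $\Phi_k$ is injective on the span $\Sym^{\leq k}(W)$ of the
words of length at most $k$. Indeed, let $P\neq0$ lie in this span, and
let $P_m$ be its non-zero component of the largest length $m$. Follow
$\Phi_k$ by the projection onto
$(B^+)^{\otimes m}\otimes\R^{\otimes(k-m)}$. The resulting map kills all
the words of length less than $m$. It sends a word $a_1\cdots a_m$ in
homogeneous elements of $W$ to
$$k^{-m}\sum_{\sigma\in S_m}\pm\,
a_{\sigma(1)}\otimes\ldots\otimes a_{\sigma(m)}\;,$$
with the Koszul signs. The composition of this symmetrization with the
multiplication $W^{\otimes m}\to\Sym(W)$ is $m!\,k^{-m}$ times the
identity. Hence the image of $P$, which coincides with that of $P_m$, is
non-zero, and the claim follows.

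Now let $R\in\cC\otimes\Sym(W)$ be a non-zero element of pure degree.
Choose $k\geq1$ so that $R\in\cC\otimes\Sym^{\leq k}(W)$. By the claim,
$$(\mathrm{id}\otimes\Phi_k)(R)\in\Hb^*(G)\otimes B^{\otimes k}$$
does not vanish. Its image under the iterated cross product is exactly
$\Psi_k(R)$. Applying Lemma~\ref{lem-cross} $k$ times we get
$\Psi_k(R)\neq0$. By Proposition~\ref{prop-norm},
$$\|\Psi(R)\|\geq\|\Psi_k(R)\|>0\;.$$
Thus $\Psi$ is injective. \qed

\end{document}
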